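\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Special groups are smoothly CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact special cube complex is homotopy equivalent to a locally convex retract of a closed Riemannian manifold of nonpositive curvature. Every group with a geometric, virtually special action on a CAT(0) cube complex acts convex cocompactly on a Hadamard manifold.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\begin{defn}
A \emph{Hadamard manifold} is a complete, simply connected Riemannian manifold of nonpositive sectional curvature. We call a group \emph{smoothly CAT(0)} if it acts properly by isometries on a Hadamard manifold, and cocompactly on a nonempty closed convex invariant subset.
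\end{defn}

CAT(0) groups generalize the fundamental groups of compact nonpositively curved manifolds. Most known examples, however, come from gluing singular spaces. In this way Alibegovi\'c and Bestvina~\cite{AB} proved that limit groups are CAT(0), Bumagin and Kharlampovich~\cite{BK} extended the result to $\mathbb Z^n$-free groups, and Brown~\cite{Brown} proved that hyperbolic limit groups are CAT($-1$). Coarse geometry alone does not provide such spaces: the question recalled in~\cite{BK}, whether every hyperbolic group is CAT(0), is answered negatively in~\cite{OpenAI}. The largest supply of examples comes from cube complexes, in particular from the special cube complexes of Haglund and Wise~\cite{HW}. We ask whether these groups actually need singular spaces.

Some CAT(0) groups do. A group acting geometrically on a thick $\tilde A_2$-building fixes a point whenever it acts on a Hadamard manifold~\cite{IN}. For special groups there are obstructions once the dimension is prescribed. Davis, Januszkiewicz and Lafont~\cite{DJL} found a closed $4$-manifold, covered by the Davis complex of a right-angled Coxeter group, whose fundamental group is not that of any closed nonpositively curved Riemannian manifold. Special groups are linear over $\mathbb Z$~\cite{HW}, so they act properly on symmetric spaces. This does not settle the question, since a Zariski dense convex cocompact subgroup of a simple Lie group of higher rank is a lattice~\cite{KL}.

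The known positive results mostly smooth a space that is already a manifold. They include the graph manifolds of Gromov~\cite{Gromov} and Leeb~\cite{Leeb}, the ramified coverings of Gromov and Thurston~\cite{GT} and of Fornari and Schroeder~\cite{FS}, and Ontaneda's Riemannian hyperbolization~\cite{Ontaneda}. Closest to our work is a theorem of Hu~\cite{Hu}: a finite nonpositively curved polyhedron is a retract of a closed manifold with a \emph{polyhedral} metric of nonpositive curvature. For special cube complexes we obtain a Riemannian metric (cf.\ Theorem~\ref{thm:closed}).

\begin{thm}\label{thm:intro1}
Let $X$ be a compact special cube complex whose hyperplanes can be coloured with $k$ colours so that crossing hyperplanes have different colours. Then there are a closed $2k$-dimensional Riemannian manifold $M$ of nonpositive curvature and a compact, locally convex submanifold with corners $N\subset M$ of codimension $0$ such that
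\begin{enumerate}
\item $N$ is homotopy equivalent to $X$;
\item there is a $1$-Lipschitz retraction $M\to N$.
\end{enumerate}
They can be chosen so that $N$ is arbitrarily close to $X$ in the Gromov--Hausdorff distance.
\end{thm}

Every compact special cube complex has such a colouring for some $k$. The manifold $M$ is locally a Riemannian product of surfaces, so its curvature operator is nonpositive as well.

An action on a CAT(0) cube complex is \emph{virtually special} if some subgroup of finite index acts freely with special quotient. Our second result applies to the whole group, and allows torsion (cf.\ Theorem~\ref{thm:virtual}).

\begin{thm}\label{thm:intro2}
A group $G$ with a proper, cocompact, virtually special action on a CAT(0) cube complex is smoothly CAT(0). Moreover, $G$ is a retract of a group acting properly and cocompactly on a Hadamard manifold. If $G$ is torsion-free, it is the fundamental group of a locally convex retract of a closed nonpositively curved Riemannian manifold.
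\end{thm}

To our knowledge the first assertion is new even for general right-angled Artin groups. For them the construction gives an explicit dimension.

\begin{cor}\label{cor:raag}
The right-angled Artin group and the right-angled Coxeter group of a finite graph $\Gamma$ act convex cocompactly on Hadamard manifolds of dimension $2\chi(\Gamma)$, where $\chi(\Gamma)$ is the chromatic number.
\end{cor}

\begin{exmp}
Let $L$ be the barycentric subdivision of a finite $d$-dimensional complex with $H_d(L;\mathbb Z/2)\neq0$. Its $1$-skeleton has chromatic number $d+1$. By~\cite{ADOS}, the right-angled Artin group of $L$ does not act properly on any contractible manifold of dimension less than $2d+2$. Thus the dimension in Theorem~\ref{thm:intro1} and Corollary~\ref{cor:raag} is optimal in this case.
\end{exmp}

Theorem~\ref{thm:intro2} applies to the $4$-manifold groups of~\cite{DJL}, so their obstruction disappears after thickening. By Agol's theorem~\cite{Agol} it also applies to all cocompactly cubulated hyperbolic groups. By~\cite{Wise} it applies to a finite index subgroup of every limit group, and the convex set then has isolated flats by~\cite{HK}. The hypothesis of virtual specialness cannot be dropped. Indeed, for cocompact lattices in a product of two trees it is also necessary (Proposition~\ref{prop:trees}).

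Two questions remain open here. We do not decide whether every smoothly CAT(0) cubulated group is virtually special. We also do not prove that every $\mathbb Z^n$-free group is smoothly CAT(0), since our method needs a cocompact cubulation.

The proof replaces each vertex of the cube complex by a flat block with one arm for each label of an edge. If two labels do not commute, we delete the points that lie deep in both arms. This leaves a reflex crease of codimension two. The main point is to use a different depth for every pair of labels. Creases through a common point then involve disjoint sets of coordinates, and each can be smoothed inside its own two-dimensional factor. The smoothing of a cone is classical, as in~\cite{GT,FS}, and the closed manifold comes from the reflection trick of Davis~\cite{Davis}.

\medskip

Section~\ref{sec:prelim} restates specialness in terms of edge labellings and deals with their symmetries. In Section~\ref{sec:blocks} we construct the blocks and their metrics. We assemble them and prove the theorems in Section~\ref{sec:gluing}. Our reference for CAT(0) geometry is~\cite{BH}.

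\section{Cube complexes and labellings}\label{sec:prelim}

\subsection{Labellings}

Let $X$ be a CAT(0) cube complex with edges of length $1$. Let $\Gamma$ be a finite simple graph with vertex set $S$. A \emph{clique} is a set of pairwise adjacent elements of $S$.

\begin{defn} \textbf{(Labelling)}
A \emph{$\Gamma$-labelling} of $X$ assigns an element of $S$ to each edge of $X$ so that the following hold.
\begin{enumerate}
\item[(L1)] Opposite edges of a square have the same label.
\item[(L2)] Distinct edges at a vertex have distinct labels.
\item[(L3)] A set of edges at a vertex spans a cube if and only if their labels form a clique.
\end{enumerate}
We write $S(x)$ for the set of labels of the edges at the vertex $x$.
\end{defn}

For example, the Davis complex of the right-angled Coxeter group of $\Gamma$ has a $\Gamma$-labelling, which the group preserves. In general, the edges of a cube $\sigma$ at any one of its vertices have the same set of labels, which we denote by $S(\sigma)$.

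\begin{lem}\label{lem:transport}
Let $\sigma$ be a cube, and let $v\in S$ be adjacent to every element of $S(\sigma)$. If $v\in S(x)$ for one vertex $x$ of $\sigma$, then $v\in S(y)$ for every vertex $y$ of $\sigma$.
\end{lem}

\begin{proof}
By (L3), $\sigma$ and the edge labelled $v$ at $x$ span a cube $\sigma\times[0,1]$. Now apply (L1).
\end{proof}

\subsection{Special cube complexes}

A connected nonpositively curved cube complex is \emph{special} if its hyperplanes are embedded and two-sided, no hyperplane directly self-osculates, and no two hyperplanes inter-osculate. Its \emph{crossing graph} $\Delta$ has a vertex for each hyperplane and an edge for each pair of crossing hyperplanes. Haglund and Wise~\cite{HW} proved that the natural map from a special complex to the Salvetti complex of $\Delta$ is a local isometry. They also proved that covers of special complexes are special. The Salvetti complex of $\Delta$ is itself special, with crossing graph $\Delta$.

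\begin{lem}\label{lem:special}
Let $G_0$ act freely on a CAT(0) cube complex $X$, with compact special quotient and crossing graph $\Delta$. Then the cubical subdivision of $X$ has a $G_0$-invariant $\Gamma$-labelling with $\chi(\Gamma)=\chi(\Delta)$. Every automorphism of $X$ that normalizes $G_0$ permutes the labels by an automorphism of $\Gamma$.
\end{lem}

\begin{proof}
Let $\Gamma$ have two vertices $u^+,u^-$ for each vertex $u$ of $\Delta$. Join $u^\pm$ to $v^\pm$ whenever $u$ and $v$ are adjacent in $\Delta$. Clearly $\chi(\Gamma)=\chi(\Delta)$.

The Salvetti complex is the union of the coordinate tori of $(\mathbb R/\mathbb Z)^{V(\Delta)}$ that correspond to cliques of $\Delta$. Label an edge of its subdivision $u^+$ if the $u$-coordinate runs over $[0,\frac12]$ along it, and $u^-$ if it runs over $[\frac12,1]$. At each vertex there is at most one edge with a given label. Edges at a vertex form the corner of a cube exactly when they point in distinct, pairwise adjacent coordinate directions. Thus (L1)--(L3) hold.

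A local isometry embeds each link as a full subcomplex, and remains a local isometry after subdivision. So the three conditions hold for the labelling pulled back to the subdivision of $X$. The labels correspond to the $G_0$-orbits of hyperplanes of the subdivision, and adjacency corresponds to crossing. This gives the last assertion.
\end{proof}

\subsection{Symmetries of a labelling}

In Section~\ref{sec:blocks} we shall order the non-neighbours of each label. This can be done equivariantly if the labels are permuted freely, which the next lemma arranges.

\begin{lem}\label{lem:free}
Let $G$ act properly and cocompactly on a $\Gamma$-labelled CAT(0) cube complex $X$, permuting the labels by automorphisms of $\Gamma$. Then $G$ has an action with the same properties on a $\Gamma'$-labelled CAT(0) cube complex $X'$, such that an element fixing one label fixes all of them.
\end{lem}

\begin{proof}
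Let $A$ be the image of $G$ in the finite group $\operatorname{Aut}(\Gamma)$. Put
\[
X'=\bigcup_\sigma\sigma^A\subset X^A,
\]
where $\sigma$ runs over the cubes of $X$. Let $G$ act by $(gx)_\alpha=g\,x_{g^{-1}\alpha}$. The action is proper and cocompact. Averaging the coordinates in each cube gives a deformation retraction of $X'$ onto the diagonal, so $X'$ is contractible.

An edge of $X'$ moves one coordinate $\alpha$ along an edge of $X$ with some label $u$. Give it the label $(u,\alpha)$. Two distinct vertices $(u,\alpha)$ and $(v,\beta)$ of $\Gamma'$ are declared adjacent if $u=v$ or if $u,v$ are adjacent in $\Gamma$. An element $g$ sends $(u,\alpha)$ to $(gu,g\alpha)$, so $A$ permutes the new labels freely. Conditions (L1) and (L2) are clear.

To check (L3), consider a set of edges at a vertex $x=(x_\alpha)$ of $X'$. If they span a cube, they lie in one $\sigma^A$, and their labels form a clique. Conversely, suppose that their labels form a clique. Let $\tau$ be the smallest cube of $X$ containing all the $x_\alpha$. An edge at $x$ labelled $(u,\alpha)$ lies in $\sigma^A$ for some cube $\sigma\supset\tau$ with $u\in S(\sigma)$. Hence either $u\in S(\tau)$, or $u$ is adjacent to all of $S(\tau)$ and occurs at every vertex of $\tau$. Therefore the labels $u$ of all our edges, together with $S(\tau)$, form a clique of labels at a vertex of $\tau$. They span a cube $\sigma'\supset\tau$. By (L2) all our edges lie in the cube $(\sigma')^A$, and so they span a face of it.

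By (L3) the links of $X'$ are flag complexes, so $X'$ is CAT(0).
\end{proof}

\section{Structure of the blocks}\label{sec:blocks}

\subsection{Sectors}

We first straighten a reflex corner in dimension two. For $\pi<\theta<2\pi$ and $\rho>0$, fix a smooth nonincreasing function $h=h_{\theta,\rho}$ on $[0,\infty)$ that equals $\theta/\pi$ near $0$ and equals $1$ on $[\rho,\infty)$. Let $\Sigma_\theta$ be the sector $\{r\ge0,\ 0\le\varphi\le\theta\}$ with the metric
\begin{equation}\label{e:sector}
h(r)^2dr^2+r^2d\varphi^2.
\end{equation}
This is the flat metric plus the tensor $(h(r)^2-1)\,dr^2$, which vanishes for $r\ge\rho$.

\begin{lem}\label{lem:sector}
The double of $\Sigma_\theta$ along its whole boundary is a smooth complete surface of nonpositive curvature. The boundary of $\Sigma_\theta$ is a single geodesic in it.
\end{lem}

\begin{proof}
Put $\lambda=\theta/\pi$ and $\varphi=\lambda\psi$. The double is the plane with polar coordinates $(r,\psi)$, $\psi\in\mathbb R/2\pi\mathbb Z$, and metric $h^2dr^2+\lambda^2r^2d\psi^2$. Near the origin this is the Euclidean metric $\lambda^2(dr^2+r^2d\psi^2)$. Elsewhere its curvature is $h'/(rh^3)\le0$. The boundary of $\Sigma_\theta$ is the fixed set of the isometry $\psi\mapsto-\psi$.
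\end{proof}

\begin{defn}\label{defn:product} \textbf{(Space of product type)}
A \emph{model factor} is a line, a half-line, or one of the surfaces $\Sigma_\theta$. A length space $Z$ is \emph{of product type} if every point $p$ has a neighbourhood isometric to an open subset of a finite product of model factors.

A \emph{system of faces} for $Z$ is a finite indexed family of closed subsets $F_\tau$ with the following property. For every $p$ the product neighbourhood can be chosen so that the indices $\tau$ with $p\in F_\tau$ correspond bijectively to the factors in which $p$ is a boundary point. Near $p$, the face $F_\tau$ is the set of points whose coordinate in the corresponding factor lies on the boundary.
\end{defn}

Isometries between Riemannian manifolds are smooth. Hence a space of product type is a Riemannian manifold with corners. It has nonpositive curvature, and its faces are totally geodesic and meet at right angles.

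\subsection{Flat blocks}\label{sub:flat}

Let $X$ be a $\Gamma$-labelled CAT(0) cube complex. Fix a partition $S=S_1\sqcup\dots\sqcup S_k$ into nonempty \emph{colours}, none of which contains two adjacent labels. Fix a number $0<\delta<\frac14$.

For each colour we build a flat surface $P_i$. Start with a regular polygon with $m=|S_i|+2$ edges of length $\delta$. Attach to each edge a rectangle of width $\delta$, called an \emph{arm}. There is one arm of length $\frac12$ for each label $u\in S_i$, and there are two \emph{spare} arms of length $\delta$. The boundary of $P_i$ consists of the $m$ ends of the arms and of $m$ \emph{sides}. Each side is a broken line through one vertex of the polygon, where the interior angle of $P_i$ is $2\pi-2\pi/m>\pi$.

For $u\in S_i$ define $t_u\colon P_i\to[0,\frac12]$ to be the distance from the polygon on the arm of $u$, and $0$ off that arm. We regard $t_u$ as a function on
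\[
P=P_1\times\dots\times P_k,
\]
which has dimension $2k$ and carries the flat product metric $g_0$.

A \emph{conflict} is a pair $\{u,v\}$ of nonadjacent labels of different colours. For each conflict choose two numbers $a_{uv},a_{vu}\in(0,\delta)$, subject only to the condition
\begin{equation}\label{e:distinct}
a_{uv}\ne a_{uw}\quad\text{whenever } v\ne w.
\end{equation}

\begin{defn} \textbf{(Block)}
The \emph{block} $B_x$ of a vertex $x$ of $X$ is the set of points of $P$ that satisfy
\begin{align}
&t_u\le a_{uv}\ \text{ or }\ t_v\le a_{vu} &&\text{for every conflict }\{u,v\},\label{e:conflict}\\
&t_u\le\delta &&\text{for every }u\in S\setminus S(x).\label{e:missing}
\end{align}
\end{defn}

Two properties follow at once from the definition.
\begin{enumerate}
\item[(B1)] If $p\in B_x$ and $t_u(q)\le t_u(p)$ for all $u$, then $q\in B_x$.
\item[(B2)] If $p\in B_x$ and $t_u(p)>\delta$, then $u\in S(x)$, and $t_v(p)<\delta$ for every label $v\ne u$ that is not adjacent to $u$.
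\end{enumerate}
In (B2), if $u$ and $v$ have the same colour then $t_v(p)=0$, and otherwise $t_v(p)\le a_{vu}$. In particular, the labels $u$ with $t_u(p)>\delta$ form a clique in $S(x)$.

The \emph{doors} of $B_x$ are the subsets $\{t_u=\frac12\}$, $u\in S(x)$. Its \emph{walls} are the following subsets, each indexed by its \emph{type}.
\begin{enumerate}
\item[(W1)] For each side of $P_i$, and each end of a spare arm of $P_i$, the points whose $i$-th coordinate lies on it.
\item[(W2)] For each label $u\notin S(x)$, the points with $t_u=\delta$.
\item[(W3)] For each conflict $\{u,v\}$, the points with $t_u\ge a_{uv}$ and $t_v\ge a_{vu}$.
\end{enumerate}
The types belong to a finite set that does not depend on $x$.

\subsection{The metric}

By~\eqref{e:distinct} we can choose $\rho>0$ so that, for each fixed $u$, the numbers $0$, $\delta$, $\frac12$ and the $a_{uv}$ are more than $3\rho$ apart from one another. In particular $\rho<\delta/3$.

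For a conflict $\{u,v\}$, condition~\eqref{e:conflict} describes a sector of angle $3\pi/2$ in the $(t_u,t_v)$-plane. The distance to its vertex is
\[
r_{uv}=\sqrt{(t_u-a_{uv})^2+(t_v-a_{vu})^2}.
\]
Define a metric $g$ on $B_x$ by adding two kinds of terms to $g_0$.
\begin{enumerate}
\item For each vertex of the polygon in each $P_i$, add $(h(r)^2-1)\,dr^2$. Here $r$ is the distance in $P_i$ to that vertex, and $h=h_{\theta,\rho}$ for the angle $\theta$ of $P_i$ there.
\item For each conflict add $(h(r_{uv})^2-1)\,dr_{uv}^2$, where $h=h_{3\pi/2,\rho}$.
\end{enumerate}
The formula for $g$ does not depend on $x$.

\begin{lem}\label{lem:key} \textbf{(Key Lemma)}
The space $(B_x,g)$ is of product type, and its doors and walls form a system of faces. The factor corresponding to a door $\{t_u=\frac12\}$ is a half-line with coordinate $\frac12-t_u$. Moreover, $g_0\le g\le4g_0$.
\end{lem}

\begin{proof}
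Fix $p=(p_1,\dots,p_k)\in B_x$. We sort the coordinates near $p$ into three groups.

\emph{Group 1.} Suppose that $p_i$ is within distance $\rho$ of a vertex of the polygon. There is only one such vertex. For all $u\in S_i$ we have $t_u(p)\le\rho$. So near $p$, the conditions~\eqref{e:conflict} and~\eqref{e:missing} that involve these labels hold automatically, and the terms of the second kind that involve them vanish. Thus $P_i$ splits off as a factor. Near $p_i$ it carries the metric~\eqref{e:sector}, and the boundary of this factor is a wall of type (W1).

Each of the remaining surfaces $P_i$ is flat near $p_i$, with no term of the first kind. If $t_u(p)>0$ for some $u\in S_i$, use on $P_i$ the Cartesian coordinates consisting of $t_u$ and the coordinate across the arm. Otherwise use Cartesian coordinates adapted to the boundary of $P_i$. In the latter case the labels of $S_i$ impose no conditions near $p$.

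\emph{Group 2.} Consider the conflicts $\{u,v\}$ with $r_{uv}(p)\le\rho$. For such a conflict $|t_u(p)-a_{uv}|\le\rho$. By the choice of $\rho$, the number $t_u(p)$ is positive and is more than $2\rho$ away from $\delta$, from $\frac12$, and from every $a_{uw}$ with $w\ne v$. The same is true with $u$ and $v$ interchanged. This has two consequences. First, these conflicts are pairwise disjoint sets of labels. Second, every other inequality for $t_u$ or $t_v$ that appears in~\eqref{e:conflict} or~\eqref{e:missing} is either true throughout a neighbourhood of $p$ or false throughout it. Hence the pair $(t_u,t_v)$ splits off as a factor. It ranges over an open subset of $\Sigma_{3\pi/2}$, and the boundary of this factor is the wall of type $\{u,v\}$.

\emph{Group 3.} All other terms added to $g_0$ vanish near $p$. So the remaining coordinates are Euclidean. A conflict $\{u,v\}$ with $r_{uv}(p)>\rho$ imposes near $p$ either no condition, or a single inequality that is an equality at $p$, say $t_u\le a_{uv}$. In the second case $t_u$ does not belong to Group 2. By the choice of $\rho$, it is subject to no other inequality that is an equality at $p$. The other possible conditions are~\eqref{e:missing}, the ends of the arms and the sides of the $P_i$. Each of these also restricts a single coordinate, and no coordinate is restricted twice. So every coordinate in this group ranges over a line or a half-line, and the end of each half-line is one door or one wall.

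This gives the product decomposition, and distinct factors correspond to distinct doors or types of walls. The last assertion holds in each factor, since $1\le h\le2$.
\end{proof}

\section{Gluing Riemannian manifolds}\label{sec:gluing}

We keep the notation of Section~\ref{sec:blocks}. Let a group $G$ act properly and cocompactly on $X$, and assume one of the following.
\begin{enumerate}
\item[(a)] $G$ preserves the labels. In this case the colouring is arbitrary.
\item[(b)] $G$ permutes the labels by automorphisms of $\Gamma$, and an element fixing one label fixes all of them. In this case we give each label its own colour.
\end{enumerate}
In case (a), let $G$ act trivially on $P$. In case (b), the surfaces $P_i$ are copies of one surface with three arms, and $G$ acts on $P$ by permuting them. We choose the numbers $a_{uv}$ for one label $u$ in each orbit, and extend the choice by $a_{\gamma u,\gamma v}=a_{uv}$ for $\gamma\in G$. This is well defined by (b), and it respects~\eqref{e:distinct}.

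In both cases each $\gamma\in G$ maps $(B_x,g)$ isometrically onto $(B_{\gamma x},g)$ and permutes the types of walls.

Let $Z$ be the quotient of $\coprod_x B_x$ by the equivalence relation generated by
\[
(x,p)\sim(y,p)\quad\text{if $x,y$ are joined by an edge labelled $u$ and } t_u(p)=\tfrac12.
\]
The proof of the next lemma shows that $p\in B_x$ then implies $p\in B_y$.

\begin{lem}\label{lem:glue}
The space $Z$ is of product type and has dimension $2k$. The unions $F_\tau$ of the walls of each type $\tau$ form a system of faces. The group $G$ acts on $Z$ properly and cocompactly by isometries, and it permutes these faces.
\end{lem}

\begin{proof}
Let $p\in B_x$ and $T=\{u\mid t_u(p)=\frac12\}$. By (B2) and (L3), the edges at $x$ with labels in $T$ span a cube $\sigma$. We claim that, for every vertex $y$ of $\sigma$, the blocks $B_x$ and $B_y$ and their walls coincide near $p$.

Only condition~\eqref{e:missing} and the walls (W2) depend on the vertex. The labels in $T$ belong to both $S(x)$ and $S(y)$. A label adjacent to all of $T$ belongs to both or to neither, by Lemma~\ref{lem:transport}. Any other label $v$ satisfies $t_v<\delta$ near $p$, by (B2), so it does not matter whether $v$ is present. This proves the claim.

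The equivalence class of $(x,p)$ therefore consists of the points $(y,p)$, where $y$ is a vertex of $\sigma$. By Lemma~\ref{lem:key}, each of them has a neighbourhood $U\times[0,\eta)^T$ in its block. Here $U$ is the same open subset of a product of model factors for all $y$, and the faces of $U$ are the walls. These $2^{|T|}$ neighbourhoods are glued to form $U\times(-\eta,\eta)^T$. This proves the first two assertions.

The blocks are compact and form a locally finite cover of $Z$, indexed equivariantly by the vertices of $X$. The last assertion follows.
\end{proof}

In the next lemma the constants in $O(\delta)$ depend only on $\Gamma$.

\begin{lem}\label{lem:homotopy}
There are $G$-equivariant $(1+O(\delta))$-Lipschitz maps $\pi\colon Z\to X$ and $j\colon X\to Z$ such that $\pi j$ and $j\pi$ are homotopic to the identity and move points by $O(\delta)$. In particular, $Z$ is contractible.
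\end{lem}

\begin{proof}
By (L3), the points of $X$ that lie in a cube at $x$ and have all coordinates, measured from $x$, at most $\frac12$ form the set
\[
K_x=\{s\in[0,\tfrac12]^{S(x)}\mid\text{the support of $s$ is a clique}\}.
\]
The complex $X$ is obtained from the sets $K_x$ by the same gluing rule as $Z$, with $s_u$ in place of $t_u$.

Define $\pi\colon B_x\to K_x$ by
\[
\pi(p)_u=\max\Big\{0,\ \frac{t_u(p)-\delta}{1-2\delta}\Big\}.
\]
It takes values in $K_x$ by (B2). It is $(1-2\delta)^{-1}$-Lipschitz for $g_0$, and hence for $g$.

The \emph{axis} of an arm of $P_i$ is the segment from the centre $o_i$ of the polygon to the midpoint of the end of that arm. The axis of a labelled arm has length $\frac12+O(\delta)$, and we parametrize it linearly by $[0,\frac12]$. If $s\in K_x$, then at most one $u\in S_i$ has $s_u>0$. Let the $i$-th coordinate of $j(s)$ be the point with parameter $s_u$ on the axis of $u$, or $o_i$ if there is no such $u$.

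For each conflict $\{u,v\}$, one of $t_u,t_v$ vanishes at $j(s)$. For $u\notin S(x)$, the function $t_u$ vanishes there. Thus $j(s)\in B_x$, and $r_{uv}>\rho$ at this point. The axes also stay at distance at least $\delta/2>\rho$ from the vertices of the polygons. So $g=g_0$ along the image of $j$, and $j$ is $(1+O(\delta))$-Lipschitz. Both $\pi$ and $j$ respect the gluings and are equivariant.

The map $\pi j$ applies to every coordinate $s_u$ a nondecreasing function that fixes $0$ and $\frac12$ and is within $O(\delta)$ of the identity. The linear homotopy to the identity stays in $K_x$ and respects the gluings.

The map $j\pi$ acts separately on each $P_i$. It sends a point on the arm of $u$ with $t_u>\delta$ to a point of the axis of $u$ at which $t_u$ is no larger. It sends all other points to $o_i$. We deform the identity of $P_i$ to this map in two steps. First retract $P_i$ onto the union of the axes without changing any $t_u$. Then slide along the axes towards $o_i$. No $t_u$ increases during this homotopy, and the value $t_u=\frac12$ is preserved. So by (B1) the product homotopy stays in $B_x$, and it respects the gluings. Its tracks can be taken of length $O(\delta)$ for $g_0$, and hence for $g\le4g_0$.
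\end{proof}

We now remove the boundary by reflection, following~\cite{Davis}.

\begin{prop}\label{prop:reflect}
The space $Z$ embeds $G$-equivariantly, as a locally convex submanifold with corners, in a connected $2k$-dimensional Riemannian manifold $\widehat M$ without boundary. This manifold is complete, is locally a product of nonpositively curved surfaces, and carries a proper cocompact isometric action of $G$. There is an equivariant $1$-Lipschitz retraction $\widehat M\to Z$.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the finite set of types $\tau$ with $F_\tau\ne\emptyset$. Let $D=(\mathbb Z/2)^{\mathcal T}$, with basis $(e_\tau)$. Define $\widehat M$ as the quotient of $D\times Z$ by the equivalence relation generated by
\[
(d,z)\sim(d+e_\tau,z),\qquad z\in F_\tau.
\]
It is connected. At any point of $Z$, distinct factors with boundary correspond to distinct types. So $\widehat M$ is locally obtained by doubling each of these factors separately. The double of a half-line is a line, and the double of $\Sigma_\theta$ is described in Lemma~\ref{lem:sector}. The dimension is even, so the lines can be grouped into flat planes. Thus $\widehat M$ is locally a product of smooth nonpositively curved surfaces.

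The subspace $Z=\{0\}\times Z$ is locally a product of convex subsets of the factors, so it is locally convex. The map $(d,z)\mapsto z$ is a $1$-Lipschitz retraction. The group $G$ acts on $D$ by permuting the types, and on $\widehat M$ by $\gamma(d,z)=(\gamma d,\gamma z)$. The retraction is equivariant. The action is proper and cocompact because $D$ is finite, and so $\widehat M$ is complete.
\end{proof}

\begin{thm}\label{thm:labelled}
Under either hypothesis \textup{(a)} or \textup{(b)}, the group $G$ acts convex cocompactly on a Hadamard manifold $\mathcal H$ of dimension $2k$. It is a retract of a group acting properly and cocompactly on $\mathcal H$. If $G$ is torsion-free, then $M=\widehat M/G$ is a closed nonpositively curved manifold, and $N=Z/G$ is a locally convex $1$-Lipschitz retract of $M$ that is homotopy equivalent to $X/G$.
\end{thm}

\begin{proof}
Let $\mathcal H$ be the universal cover of $\widehat M$. It is a Hadamard manifold. Let $\widehat G$ be the group of pairs consisting of an element of $G$ and a lift to $\mathcal H$ of the isometry it induces. Then $\widehat G$ acts properly and cocompactly on $\mathcal H$, and it surjects onto $G$.

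By Lemma~\ref{lem:homotopy}, $Z$ is simply connected, so it lifts homeomorphically to a subset $Z'\subset\mathcal H$. This subset is closed, connected and locally convex. Hence it is convex~\cite[Proposition II.4.14]{BH}. The stabilizer of $Z'$ in $\widehat G$ maps isomorphically onto $G$ and acts cocompactly on $Z'$. This proves the first two assertions.

If $G$ is torsion-free, then its proper actions on $X$ and on $\widehat M$ are free. The embedding and the retraction of Proposition~\ref{prop:reflect} descend to the quotients. The spaces $Z$ and $X$ are contractible, so $N$ and $X/G$ are both classifying spaces for $G$. They are therefore homotopy equivalent.
\end{proof}

\begin{thm}\label{thm:closed}
Every compact special cube complex $Y$ whose crossing graph is $k$-colourable is homotopy equivalent to a locally convex $1$-Lipschitz retract $N$ of a closed $2k$-dimensional Riemannian manifold of nonpositive curvature. For every $\varepsilon>0$ one can take $N$ within Gromov--Hausdorff distance $\varepsilon$ of $Y$.
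\end{thm}

\begin{proof}
Let $X$ be the subdivided universal cover of $Y$, rescaled to have edges of length $1$. The torsion-free group $G=\pi_1Y$ preserves the labelling of Lemma~\ref{lem:special}, and the labels can be coloured with at most $k$ colours. If fewer than $k$ are used, add new labels that occur on no edge, each with a new colour. Now apply Theorem~\ref{thm:labelled} in case (a).

The maps of Lemma~\ref{lem:homotopy} descend to $N$ and $X/G$. They show that the Gromov--Hausdorff distance between these spaces tends to $0$ with $\delta$. It remains to rescale by $\frac12$.
\end{proof}

This proves Theorem~\ref{thm:intro1}. For Corollary~\ref{cor:raag}, apply Theorem~\ref{thm:labelled} in case (a) to the subdivided universal cover of the Salvetti complex and to the Davis complex. The following statement is Theorem~\ref{thm:intro2}.

\begin{thm}\label{thm:virtual}
If $G$ has a proper, cocompact, virtually special action on a CAT(0) cube complex, then $G$ satisfies the conclusions of Theorem~\ref{thm:labelled} for a suitable $X$ and $k$.
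\end{thm}

\begin{proof}
Covers of special complexes are special, so there is a normal subgroup $G_0$ of finite index that acts freely with special quotient. By Lemma~\ref{lem:special}, the subdivision has a labelling whose labels are permuted by $G$. Lemma~\ref{lem:free} replaces it by a labelled complex satisfying (b).
\end{proof}

Finally we show that cubulation alone is not enough. Let $T_1,T_2$ be regular trees of finite valence at least $3$. A cocompact lattice in $\operatorname{Aut}T_1\times\operatorname{Aut}T_2$ is \emph{reducible} if both of its projections are discrete. The simple groups of Burger and Mozes~\cite{BM} are lattices that are not reducible.

We use Monod's superrigidity theorem~\cite{Monod} in the following form. Let $G$ be a cocompact lattice with dense projections in a product $G_1\times G_2$ of locally compact $\sigma$-compact groups. Suppose that $G$ acts on a proper CAT(0) space with no fixed point at infinity. Then on some nonempty closed convex invariant subset the action extends continuously to $G_1\times G_2$.

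\begin{prop}\label{prop:trees}
For a cocompact lattice $G<\operatorname{Aut}T_1\times\operatorname{Aut}T_2$, the following are equivalent:
\begin{enumerate}
\item $G$ is reducible;
\item the action on $T_1\times T_2$ is virtually special;
\item $G$ is smoothly CAT(0).
\end{enumerate}
\end{prop}

\begin{proof}
If $G$ is reducible, then the quotient by some subgroup of finite index is a product of two finite graphs, which is special. So (1) implies (2). By Theorem~\ref{thm:virtual}, (2) implies (3).

Suppose that $G$ acts properly and cocompactly on a closed convex subset $C$ of a Hadamard manifold. A central element of $G$ has bounded displacement on both trees, so the centre is trivial. We claim that $G$ fixes no point of $\partial C$. Otherwise a finite generating set has bounded displacement along a ray. Take infinitely many $\gamma_n\in G$ that carry a base point to within a fixed distance of this ray. By properness, two of them conjugate the generating set in the same way. Their ratio is a nontrivial central element, a contradiction.

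Let $G_i$ be the closure of the $i$-th projection of $G$. By Monod's theorem, $G_1\times G_2$ acts continuously on a closed convex subset $C'\subset C$, extending the action of $G$. This action is proper, because $G$ is cocompact in $G_1\times G_2$ and acts properly. So its kernel is compact. A compact normal subgroup of $G_1\times G_2$ fixes a nonempty invariant subtree of each $T_i$. The actions on the trees are minimal, so the kernel is trivial.

The relative interior of $C'$ is a Riemannian manifold, and its isometry group is a Lie group. A Lie group has no small subgroups, while the identity of $G_1\times G_2$ has a neighbourhood basis of open subgroups. Hence the kernel is also open. Thus $G_1$ and $G_2$ are discrete, and $G$ is reducible.
\end{proof}

\end{document}
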